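\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\gr}{\mathrm{gr}}
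\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GKdim}{GKdim}

\title{Artin's Conjecture for Generic Smooth Noncommutative Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Artin has conjectured a short list of the division algebras that occur as function fields of noncommutative projective surfaces. We prove the conjecture for smooth complex surfaces that are generic, in the sense that the Serre functor has no periodic points, and whose canonical class is not numerically trivial.

No commutative curve, normal element or exceptional collection is assumed to exist, and nothing is assumed about the sign of the canonical class or the irregularity. We show that the points of such a surface form an anticanonical union of elliptic curves. Then either the polarisation is anticanonical and the surface is birational to a Sklyanin algebra, or the function field is an Ore extension of the function field of an elliptic curve.
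\end{abstract}

\tableofcontents

\section{Introduction}

In algebraic terms a noncommutative projective surface is a connected graded noetherian domain of Gelfand--Kirillov dimension three. Artin has proposed a list of the birational classes of such surfaces, whose generic member is the class of the Sklyanin algebra. A good deal is known about the algebras inside this class. This paper addresses the prior question of why a generic surface should belong to the list at all.

\subsection*{First definitions and notations}

We work over $\C$. Let $A$ be a connected graded (cg) noetherian domain. Its \textit{function field} $D=D_\gr(A)$ is the degree zero part of its graded quotient ring. We write $X=\qgr A$ for the category of finitely generated graded right modules modulo finite dimensional ones, $\OO$ for the image of $A$, and $M\langle n\rangle$ for the degree shift. The \textit{dimension} of $M\in X$ is $\GKdim M-1$, and $M$ is \textit{torsion} if it is killed by passing to the graded quotient ring. A \textit{point} is a simple object of dimension $0$. Points are allowed to be fat.

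When it makes sense, $\chi(M,M')=\sum(-1)^i\dim\Ext^i(M,M')$ is the \textit{Euler form}, and $\Lambda$ is the Grothendieck group of $X$ modulo the radical of this form. The following is what we mean by a smooth surface.

\begin{hypothesis}[Standing Assumption]\label{hyp}
$A$ is a cg domain of GK dimension $3$, generated in degree one, such that:
\begin{enumerate}[(H1)]
\item $A$ is strongly noetherian and satisfies the strong $\chi$ condition of \cite{AZ01};
\item there is an exact autoequivalence $M\mapsto M\omega$ of $X$ such that $\omega[2]$ is a Serre functor of $D^b(X)$, so that $\Ext^i(M,M')^*\cong\Ext^{2-i}(M',M\omega)$;
\item $\Lambda$ has finite rank;
\item $\chi(M,p)=0$ for every torsion object $M$ and every point $p$.
\end{enumerate}
\end{hypothesis}

Conditions (H1) and (H2) hold for the smooth projective surfaces of Chan and Nyman \cite[Section~4]{CN}. Condition (H4) excludes orbifold points. All four hold for smooth commutative surfaces and for Sklyanin algebras with an automorphism of infinite order. The \textit{canonical class} is $K=[\OO\omega]-[\OO]$. We call it \textit{numerically trivial} if the Euler form is symmetric.

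\begin{definition}\label{generic}
The surface $X$ is \textit{generic} if $p\omega^j\not\cong p$ for every point $p$ and every $j\geq1$.
\end{definition}

Let $S$ be a Sklyanin algebra with elliptic curve $E$ and automorphism $\sigma$. The functor $\omega$ acts on its point modules as $\sigma^{\pm3}$. Definition~\ref{generic} is thus the intrinsic form of the usual assumption that $\sigma$ has infinite order. It does not presuppose that any points exist.

\subsection*{The main results}

Write $H$ for the class of the polarisation. Our main result is the following.

\begin{theorem}[Propositions~\ref{threshold}, \ref{ruled} and \ref{thin}, and Theorem~\ref{sklyanin}]\label{main}
Assume Hypothesis~\ref{hyp}. Suppose that $X$ is generic and that $K$ is not numerically trivial. Then one of the following holds.
\begin{enumerate}[(1)]
\item $H$ is numerically a positive multiple of $-K$, the points of $X$ have multiplicity one and form a single elliptic curve, and $D_\gr(A)\cong D_\gr(S)$ for a Sklyanin algebra $S$ whose automorphism has infinite order.
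\item $D_\gr(A)\cong\C(E)(x;\tau)$ for an elliptic curve $E$ and a translation $\tau$ of infinite order.
\end{enumerate}
In particular Artin's conjecture holds for $A$.
\end{theorem}

The first step is to compute the canonical class.

\begin{theorem}[Lemma~\ref{finite} and Corollary~\ref{canonical}]\label{main2}
Let $X$ be generic. Its points form finitely many disjoint elliptic curves $E_i$. If $\mu_i$ is the multiplicity of the points of $E_i$, then $-K=\sum\mu_iE_i$ numerically.
\end{theorem}

Thus there are no generic surfaces of general type. The hypotheses can also be put in purely ring-theoretic terms.

\begin{cor}[Proved in Section~\ref{delpezzo}]\label{cor}
Assume Hypothesis~\ref{hyp}, and that $\omega\cong\langle r\rangle$ with $r\neq0$. If $A/A_{>0}$ is the only finite dimensional simple $A$-module, then $r<0$ and $A$ is birational to a Sklyanin algebra.
\end{cor}

We do not prove Artin's conjecture in full. Our arguments say nothing about singular surfaces, about numerically trivial $K$, or about surfaces with periodic points. The last class contains the known surfaces birational to the Weyl and quantum Weyl algebras.

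The proof has three parts. In Section~\ref{canonicalsec} we count, in two ways, the members of a family of curves that contain a given curve. The count is a Chern number, and so is polynomial in the class of the given curve. This forces Theorem~\ref{main2}. In Section~\ref{dichotomy} we use the fact that the degree shift is an autoequivalence. It commutes with a translation of infinite order, and this constrains the degrees of curves so strongly that the minimal model programme ends after one step. In Section~\ref{delpezzo} we treat the del Pezzo case by constructing a commutative surface as a moduli space, and transporting its rational curves back to $X$.

\subsection*{History and motivation}

Artin's conjecture \cite{Ar} says that the function field of a noncommutative surface is finite over its centre, birationally ruled, or that of a Sklyanin algebra; see also \cite{SV}. Work on the last class has started from algebras already known to lie in it. Rogalski, Sierra and Stafford classified the maximal orders in $S^{(3)}$ \cite{RSS}, and Hipwood those in $S$ \cite{Hi}. Blowing down and minimal models are studied in \cite{RSS2,RSS3}, where the conjecture itself is described as open. These papers, like Van den Bergh's theory of blowing up \cite{VdB01} and Rains's theory of rational and ruled surfaces \cite{Ra1,Ra2}, take a commutative curve as part of the data. Rains's work on filtered deformations \cite{Ra3} starts from a central element. In the abstract setting, Chan and Nyman \cite{CN} construct a map to a curve from a given rational curve of self-intersection zero, and Chan \cite{Ch} shows that a surface with a two-dimensional family of points is birationally PI. In Theorem~\ref{main} the curves and the ruling are part of the conclusion.

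Several of our techniques are borrowed. The Chern class in Section~\ref{canonicalsec} is the one used by Ellingsrud and Str\o mme \cite{ES} to express the diagonal of a moduli space, and our compactification by pairs is dual to that of \cite{PT}. Proposition~\ref{threshold} adapts the rationality theorem of Mori theory. Modifications along an anticanonical curve follow Kuleshov and Orlov \cite{KO}. For known noncommutative surfaces, the moduli space in Section~\ref{delpezzo} is the Hilbert scheme of one point studied in \cite{DV,NS,Ra1}. The final identification uses helices, as in \cite{BP,VdB11}.

\section{Riemann--Roch and families}

Hypothesis~\ref{hyp} is in force from now on. The quotient of $X$ by its torsion objects is the category of finite dimensional $D$-vector spaces, and this defines the rank $\rk M$. Objects of equal rank differ in $\Lambda$ by a combination of torsion objects. Being a Serre functor, $\omega$ commutes with the shift.

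\begin{lemma}\label{poly}
There is $N\geq1$ such that $\chi(M',M\langle Nn\rangle)$ is a polynomial in $n$ of degree at most $\dim M$, for all $M,M'\in X$. The functor $\omega$ preserves dimension and rank.
\end{lemma}
\begin{proof}
Resolve $M'$ by sums of shifts of $\OO$. By Serre vanishing \cite[Theorem~7.4]{AZ94} there is a constant $c$ with $|\chi(M',M\langle n\rangle)|\leq c\max_{|i|\leq c}\dim M_{n+i}$ for $n\gg0$. So the eigenvalues of the shift on $\Lambda$ have modulus at most $1$, and by Kronecker's theorem they are roots of unity. Choose $N$ with $\langle N\rangle$ unipotent. As $A$ is generated in degree one, the polynomial $\chi(\OO,M\langle Nn\rangle)$ has degree exactly $\dim M$, and the first claim follows. Taking $M'=\OO\omega^{\pm1}$ gives $\dim M\omega=\dim M$. The torsion objects are those of dimension at most $1$, so $\omega$ preserves rank.
\end{proof}

\begin{notation}
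Put $M(n)=M\langle Nn\rangle$; we may enlarge $N$ later. The \textit{Hilbert polynomial} of $M$ is $\chi(\OO,M(n))$. If $M$ is torsion, $\deg M$ is its coefficient of $n$. The \textit{multiplicity} of a point is $\mu(p)=\chi(\OO,p)>0$.

A torsion object is \textit{pure} if it contains no point. A \textit{curve} is an object of dimension $1$ whose proper quotients have dimension $0$. Every torsion object has a finite filtration by curves and points, and a pure one has a filtration by curves. Curves are \textit{similar} if they have isomorphic nonzero subobjects. The \textit{points of} a curve are its simple quotients of dimension $0$. An \textit{ideal} is a torsion-free object $L$ of rank one. It is \textit{locally free} if $\Ext^1(p,L)=0$ for all points $p$.

A nonzero map between two curves, or between two ideals, is injective. Hence such objects have endomorphism ring $\C$.
\end{notation}

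\begin{lemma}\label{const}
If $T$ and $G$ are torsion, then $q(n)=\chi(T,G(n))$ is constant.
\end{lemma}
\begin{proof}
By (H4) and Serre duality we may assume $T$ and $G$ are curves. The polynomial $q$ has degree at most $1$. If it is not constant, it is positive for infinitely many $n$. For each such $n$ either $\Hom$ or $\Ext^2$ is nonzero, so $G(n)$ is similar to $T$ or to $T\omega$. Hence $G(n)$ and $G(n')$ are similar for some $n\neq n'$. Then $q(n)=q(n')$ by (H4), a contradiction.
\end{proof}

It follows that there is $u\in\Lambda_\Q$ with $\chi(M,u)=\chi(u,M)=\rk M$, and that
\[[p]=\mu(p)u,\qquad [G(n)]=[G]+n\deg(G)u,\qquad \deg G\omega=\deg G\]
for points $p$ and torsion objects $G$. Let $N^1$ be the span of the torsion classes modulo $u$. It carries the nondegenerate pairing $G\cdot G'=-\chi(G,G')$. The classes $K$ and $H=[\OO]-[\OO(-1)]$ lie in $N^1$, and $H\cdot G=\deg G$.

\subsection*{Families}

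A \textit{family} over a scheme $Z$ of finite type is a finitely generated graded $A\otimes\OO_Z$-module, flat over $Z$, taken up to truncation. Families can be described in terms of the category $X$ alone, so autoequivalences act on them \cite{AZ01}. We use generic flatness \cite{ASZ} and the following facts.

\begin{enumerate}[(F1)]
\item The quotients of a finitely generated graded module with a given Hilbert function form a projective scheme \cite[Theorem~E4.3]{AZ01}. The quotients of an object of $X$ form a separated algebraic space, locally of finite type, which is a countable union of projective schemes \cite[Theorem~E5.1]{AZ01}. So its irreducible components are projective. At a quotient $F$ with kernel $F'$ the tangent space is $\Hom(F',F)$, and the space is smooth there if $\Ext^1(F',F)=0$ \cite[Theorem~9.1]{CN}. We call these spaces Quot schemes.

\item For families $\FF,\FF'$ over $Z,Z'$ there is a complex $\RR(\FF,\FF')$ of vector bundles on $Z\times Z'$, in degrees $0,1,2$, whose fibres compute $\Ext^*(\FF_z,\FF'_{z'})$. Indeed, Serre vanishing holds uniformly for the fibres of $\FF'$, say in degrees $\geq m$. Resolve $\FF_{\geq m}$ by sums of modules $A\langle-n\rangle\otimes\VV$, with $n\geq m$ and $\VV$ a vector bundle, apply $\Hom(-,\FF')_0$, and truncate. The same resolution gives Serre duality in families, $\RR(\FF,\FF')^\vee\cong\RR(\FF',\FF\omega)[2]$.

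\item If $Z$ is smooth and projective, put $\Phi_\FF(y)=R\Gamma(Z,\FF\otimes y)\in D^b(X)$ for $y\in D^b(Z)$. From the resolution in (F2) and Serre duality on $Z$,
\begin{align*}
\RHom(M,\Phi_\FF y)&=R\Gamma(Z,\RR(M,\FF)\otimes y),\\
\RHom(\Phi_\FF y,M)&=R\Gamma(Z,\RR(\FF,M)\otimes y^\vee\otimes K_Z)[\dim Z],
\end{align*}
and similarly for two families. By the first formula the numerical class of $\RR(M,\FF)$ depends linearly on $[M]\in\Lambda$. So, by Riemann--Roch on $Z$, its Chern numbers are polynomials in $[M]$ of degree at most $\dim Z$.

\item The objects with $\End F=\C$ and $\Ext^2(F,F)=0$ form a smooth algebraic space $\fM$, locally of finite type, with tangent spaces $\Ext^1(F,F)$ and a twisted universal family. It is obtained in the usual way from the open subsets of the Quot schemes of $\OO(-n)^r$ on which $\Ext^{>0}(\OO(-n),F)=0$. An open subset of $\fM$ is separated if all nonzero maps between its members are isomorphisms. Over a curve the twist disappears by Tsen's theorem.
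\end{enumerate}

By (F1), a very general deformation of a curve is a curve: otherwise a quotient of the wrong Hilbert polynomial would specialise to the original curve.

\begin{lemma}\label{ideals}
Let $\LL$ be a family over a variety $Z$, and suppose that $\LL_{z_0}$ is an ideal. Then all nearby fibres are ideals. For $n\gg0$, the restriction of $\LL$ to a dense open subset extends to a family of nonzero subobjects of $\OO(n)$ over a smooth projective model of $Z$.
\end{lemma}
\begin{proof}
For $n\gg0$ we have $\chi(\LL_{z_0},\OO(n))>0$ and $\Ext^2(\LL_{z_0},\OO(n))=0$. So $\Hom(\LL_z,\OO(n))\neq0$ near $z_0$. The nonzero maps, up to scalars, form a projective scheme over $Z$. Injectivity is an open condition on this scheme, since it is constructible by generic flatness and stable under generisation. It holds on the whole fibre over $z_0$, hence over a neighbourhood of $z_0$. A rational section now gives a rational map to a Quot scheme of $\OO(n)$, which we resolve.
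\end{proof}

\section{Curves of points}

From now on $X$ is generic. A point $p$ then has $\Ext^2(p,p)=0$, and so $\dim\Ext^1(p,p)=1$ by (H4). If $T$ is a simple object other than $p$ and $p\omega$, then $\Ext^*(p,T)=0$, again by (H4).

\begin{prop}\label{curves}
The component $E$ of $\fM$ containing a point $p$ is an elliptic curve. Its members $p_b$ are points, and $p_b\omega\cong p_{\tau b}$ for a translation $\tau$ of infinite order. Let $\PP$ be a universal family. Then $\Phi=\Phi_\PP$ has the left adjoint $M|_E=\RR(M,\PP)^\vee$, and there is a line bundle $\NN$ such that, with $\Psi=\NN\otimes\tau_*(-)$:
\begin{enumerate}[(1)]
\item $\Phi$ is exact and fully faithful on $\coh E$, with $(\Phi y)\omega\cong\Phi\Psi y$ and $(\Phi y)|_E\cong y\oplus\Psi y[1]$;
\item if $H^0(M|_E)\to y$ is surjective, then so is the adjoint map $M\to\Phi y$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $\mu(p)$. We first claim that in a connected family with $p$ as a fibre, all fibres are points. If not, some fibre has a composition factor of smaller multiplicity, lying on a curve $E'$ for which the proposition is known. By (1), $\det(q|_{E'})$ is a fixed non-torsion element of $\Pic^0E'$ for $q\in E'$. For every other point, $q|_{E'}=0$. So $F\mapsto\det(F|_{E'})$ counts the composition factors on $E'$. This is a morphism with countable image, so it is constant, and it vanishes at $p$. This proves the claim.

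Thus $E$ is separated of dimension one, and it is dominated by a component of a Quot scheme. So it is a smooth projective curve. Suppose $E\omega\neq E$. Then $\RR(\PP,p)$ and $\RR(\PP,p\omega)$ are nonzero torsion sheaves placed in degrees $1$ and $2$ respectively. By (F3), $\chi(\Phi\OO_E,p)>0>\chi(\Phi\OO_E,p\omega)$. This is impossible since $[p]=[p\omega]$. So $\omega$ induces an automorphism $\tau$ of $E$ without periodic points. Hence $E$ is elliptic and $\tau$ is a translation of infinite order. The universal property of $\PP$ gives $\NN$ with $(\Phi y)\omega\cong\Phi\Psi y$.

The complex $\RR(\PP,\PP)$ is supported on the diagonal and the graph of $\tau$. Along the diagonal it is $T_E[-1]$, because the Kodaira--Spencer map is bijective. Along the graph it is a sheaf in degree $2$. Let $y$ be a vector bundle. Then $\RHom(\Phi y,T)$ lies in degrees $0$ and $1$ for every simple $T$, and vanishes unless $T\in E$. So $H^1(\Phi y)$ has no simple quotient, and $\Phi$ is exact. The diagonal part shows that $H^0((\Phi y)|_E)=y$, so $\Phi$ is fully faithful. For any coherent $y'$,
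\[\Hom(y',H^{-1}((\Phi y)|_E))\cong\Ext^2(\Phi y,\Phi y')^*\cong\Hom(\Phi y',\Phi\Psi y)=\Hom(y',\Psi y).\]
This proves (1) for vector bundles, and the general case follows by taking resolutions.

For (2), a simple quotient of the cokernel is some $p_b$. But $\Hom(\Phi y,p_b)=\Hom(y,\OO_b)$ injects into $\Hom(M,p_b)$. So the cokernel is zero.
\end{proof}

We record some consequences. Put $\mu=\mu(p)$ and $d=-\deg\NN$, and write $E$ also for the class in $N^1$ of $\Phi y$, with $y$ a line bundle. Then $G\cdot E=\deg(G|_E)$ and $E\cdot E=d$.

An object $M$ contains only finitely many points, so $\Ext^2(M,p_b)=0$ for almost all $b$. Hence $M|_E$ has cohomology only in degrees $-1$ and $0$. Its rank is $\mu\rk M$, and $H^{-1}(M|_E)$ is locally free if $M$ contains no point. So, by (2), a curve $G$ is either of the form $\Phi y$, or $G|_E$ is a torsion sheaf.

Define $M(-E)$ by the triangle $M(-E)\to M\to\Phi(M|_E)$. All of this is defined at the level of complexes, and by (2) we obtain an exact functor on $X$. If $M|_E$ is a sheaf, then $M(-E)\subset M$ and $M(-E)|_E\cong\Psi(M|_E)$. Also $(\Phi y)(-E)\cong\Phi\Psi y$.

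\begin{lemma}\label{finite}
There are only finitely many curves of points $E_1,\dots,E_k$. After enlarging $N$, the shift acts on each $E=E_i$ by a translation $\sigma$. If $t=\OO(\tau b-b)$ and $s=\OO(\sigma b-b)$, then in the additive group $\Pic^0E$
\begin{equation}\label{commute}
(H\cdot E)\,t+\mu d\,s=0 .
\end{equation}
In particular $d\neq0$. Moreover each $\OO(n)$ is locally free.
\end{lemma}
\begin{proof}
For $n\gg0$ the module $p(n)_{\geq0}$ is generated by $\mu$ elements of degree $0$ and has constant Hilbert function $\mu$. By (F1) these modules lie in finitely many connected families. So some shift preserves $E$. It acts on $\coh E$ as $\MM\otimes\sigma_*(-)$, where $\mu\deg\MM=H\cdot E$. It commutes with $\Psi$. So $\sigma$ is a translation, and applying the two composites to $\OO_E$ gives \eqref{commute}. As $H\cdot E>0$ and $t$ is not torsion, $d\neq0$. Distinct curves of points are orthogonal, hence linearly independent, so there are finitely many by (H3).

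For $n\gg0$ we now have $\Ext^1(\OO(-n),p)=0$ for all points $p$. The shift permutes the points, so this holds for all $n$. Serre duality gives the last claim.
\end{proof}

Every ideal $L$ embeds in some $\OO(n)$. So $L|_E$ is a sheaf, and it is a vector bundle if $L$ is locally free. We write $\mu_i$ and $\Phi_i$ for the data attached to $E_i$.

\section{The canonical class}\label{canonicalsec}

\begin{definition}
A curve $G$ is \textit{ordinary} if each $G|_{E_i}$ is the structure sheaf of a finite set of points lying in distinct $\tau$-orbits. The set may be empty.
\end{definition}

\begin{lemma}\label{hecke}
Let $G$ be ordinary, with points $p_1,\dots,p_e$. The curves similar to $G$ are ordinary curves $G^v$, indexed by $v\in\Z^e$. The points of $G^v$ are the $p_i\omega^{v_i}$, and $[G^v]=[G]-\sum v_i[p_i]$. The space $\Hom(G^v,G^w)$ is $\C$ if $v\geq w$, and is zero otherwise. If $e\geq1$, then $\Ext^2(G,G)=0$.
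\end{lemma}
\begin{proof}
Restrict $0\to G'\to G\to p_i\to0$ to the curves of points. By Proposition~\ref{curves}(1), $G'$ is ordinary, with $p_i$ replaced by $p_i\omega$. Dually, $\Ext^1(q,G)\cong\Ext^1(G,q\omega)^*$ is $\C$ if $q=p_i\omega^{-1}$, and is zero for other points $q$. The nonsplit extension reverses the previous step. Steps at different points commute, and every inclusion of curves is a sequence of steps. This proves the first claims, since $G^v$ is determined by its points.

Finally, a nonzero map $G\to G\omega$ would give $\{p_i\}=\{p_i\omega^{1+v_i}\}$ with all $v_i\geq0$. This is impossible if $e\geq1$.
\end{proof}

\begin{lemma}\label{proper}
Let $M$ be a component of $\fM$ containing a curve. There is a smooth projective variety $Z$ with a family $\FF$ of pure objects that induces a generically finite dominant rational map $Z\dashrightarrow M$.
\end{lemma}
\begin{proof}
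Take a family of members of $M$ over an \'etale chart. For $n\gg0$ we have $\chi(F,\OO(n))<0$. So after shrinking the chart there is a family of nonsplit extensions $0\to\OO(n)\to L\to F\to0$.

If $F$ is a curve, then $L$ is an ideal. For if its torsion subobject $T$ were nonzero, $L/T$ would be an extension of a zero-dimensional object by $\OO(n)$. This splits because $\OO(n)$ is locally free, and so the original extension splits.

By Lemma~\ref{ideals}, the chains $\OO(n)\subset L\subset\OO(n')$ give a rational map from the chart to the product of a Quot scheme and $\bbP\Hom(\OO(n),\OO(n'))$. Resolve it over a smooth projective model $Z$, and let $\FF$ be the family of quotients $L/\OO(n)$. These are pure, since $L$ is torsion-free and $\OO(n)$ is locally free.
\end{proof}

\begin{theorem}\label{count}
Let $G$ be an ordinary curve with points $p_1,\dots,p_e$, and put $r=G\cdot G$.
\begin{enumerate}[(1)]
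\item $[G\omega]=[G]-\sum[p_i]$.
\item If $e\geq1$, then the $p_i$ all have the same multiplicity, and $r\equiv e\pmod 2$.
\item If $e\geq1$ and $G$ is very general in its component $M$ of $\fM$, then for all but finitely many $n$ the component $M$ contains a curve similar to $G(n)$ or to $G(n)\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $e=0$ we argue by contradiction, and assume $[G\omega]\neq[G]$. As $G$ is then simple, $\Ext^2(G,G)=0$. So in all cases $G$ and the curves $G^v$, $G^v\omega$ lie in $\fM$, in components of dimension $r+1$. We break the proof into three steps.

\textit{Step 1: Chern numbers.} For each component $M$ in question fix $(Z,\FF)$ as in Lemma~\ref{proper}, and let $\delta$ be the degree of $Z\dashrightarrow M$. Put
\[P_M(x)=\frac1\delta\int_Zc_{r+1}(-\RR(x,\FF)).\]
By (F3) this is a polynomial in $[x]$ of degree at most $r+1$.

Let $x$ be a curve with the same class as $G$ in $N^1$. Then $\RR(x,\FF)$ has rank $-r$. The fibres $F$ of $\FF$ are pure of the same degree as $x$. Therefore $\Hom(x,F)\neq0$ only if $F$ is a curve containing $x$, and $\Ext^2(x,F)\neq0$ only if $F\subset x\omega$. If neither happens for any fibre, then $-\RR(x,\FF)$ is the class of a vector bundle of rank $r$, and $P_M(x)=0$.

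\textit{Step 2: Counting.} Replace $G$ by a very general deformation, which is again ordinary. The modifications $G\mapsto G^v$ can be made in families and are reversible. So all the $G^v$ and $G^v\omega$ are very general in their components. Each therefore occurs at exactly $\delta$ points of the corresponding $Z$, and $Z\dashrightarrow M$ is \'etale at these points.

Let $x=G^v$. Let $a$ be the number of members of $M$ containing $x$, and $b$ the number contained in $x\omega$. We claim that
\begin{equation}\label{porteous}
P_M(x)=a+(-1)^{r+1}b .
\end{equation}
No $F$ is counted twice, since $\Hom(x,x\omega)=0$. So if $r=-1$, the claim just says that $\chi(x,F)=1$.

Let $r\geq0$. At $F\supset x$ the minimal local model of $\RR(x,\FF)$ is a map $\OO\to\OO^{r+1}$. Its derivative is the restriction map $\Ext^1(F,F)\to\Ext^1(x,F)$. This is bijective, because $\Ext^1(F/x,F)=0$ by the proof of Lemma~\ref{hecke}. So the map is given by a system of local coordinates. At $F\subset x\omega$ the dual statement holds, because $\Hom(F,x\omega/F)=0$.

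Blow up these points, with exceptional divisors $\Delta_i$ over those of the first kind and $\Delta_j'$ over those of the second. The pullback of $-\RR(x,\FF)$ has class
\[W+\sum(\OO(\Delta_i)-\OO)+\sum(\OO(-\Delta'_j)-\OO).\]
Here $W$ is a vector bundle of rank $r$, which restricts to $T_{\bbP^r}(-1)$ on $\Delta_i$ and to its dual on $\Delta'_j$. Hence $c_{r+1}=\sum c_r(W)\Delta_i-\sum c_r(W)\Delta_j'$, and this gives \eqref{porteous}.

Now take $x=G$ and let $M$ be the component of $G$. Then $a=1$. If $e=0$, then $b=0$ by our assumption, so $P_M(G)=1$. But $P_M(G(n))=0$ for almost all $n$ by Step~1, since $G(n)$ is simple. This contradicts polynomiality, and proves (1) for $e=0$.

\textit{Step 3: Reciprocity.} Let $e\geq1$ and $\mu=\gcd\mu(p_i)$. Write
\[f(z)=\prod_i\bigl(1-z^{\mu(p_i)/\mu}\bigr)^{-1}=\sum_{j\in\Z} a_jz^j .\]
Every class $[G]-j\mu u$ is that of some $x=G^v$. By Lemma~\ref{hecke}, exactly $a_j$ curves of class $[G]$ contain $x$. Let $b_j$ be the number of curves of class $[G]$ contained in $x\omega$. Then $b_j=a_{-j-\kappa}$ if $[G\omega]=[G]-\kappa\mu u$ for an integer $\kappa$, and all $b_j$ vanish if there is no such $\kappa$.

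For $j$ in a finite interval only finitely many components contribute. Summing \eqref{porteous} over them shows that $a_j+(-1)^{r+1}b_j$ agrees on that interval with a polynomial of degree at most $r+1$. So it is a polynomial on all of $\Z$.

In particular $a_j$ is a polynomial for $j\gg0$, so $f$ has no pole other than $z=1$. Hence all $\mu(p_i)=\mu$, and the polynomial is $\binom{j+e-1}{e-1}$. Comparing values,
\[(-1)^{r+1}b_j=\tbinom{j+e-1}{e-1}\ \text{ for } j<0,\qquad b_j=0\ \text{ for } j\geq0 .\]
The largest $j$ with $b_j\neq0$ is therefore $-e$. So $\kappa$ exists and equals $e$, and $(-1)^{r+1}=(-1)^{e-1}$. This proves (1) and (2).

Finally, $b_0=0$ gives $P_M(G)=1$ for the component $M$ of $G$. So $P_M(G(n))\neq0$ for almost all $n$, and (3) follows from Step~1.
\end{proof}

\begin{cor}\label{canonical}
The pairing on $N^1$ is symmetric, $-K=\sum\mu_iE_i$, and $[G\omega]=[G]+(K\cdot G)u$ for all torsion $G$. The Euler form is symmetric if and only if $X$ has no points.
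\end{cor}
\begin{proof}
We claim that ordinary curves span $N^1$. Every ideal $L\subset\OO(n)$ has finite colength in a locally free one, namely the preimage of the largest zero-dimensional subobject of $\OO(n)/L$. So $N^1$ is spanned by the classes $[L]-[\OO(-m)]$ with $L$ locally free and $m\gg0$.

By Serre vanishing and Proposition~\ref{curves}(2), the restriction map
\[\Hom(\OO(-m),L)\to\textstyle\bigoplus_i\Hom(\OO(-m)|_{E_i},L|_{E_i})\]
is surjective. For $m\gg0$ the bundles on the right separate pairs of points and tangent vectors. So the determinant of a very general map has simple zeros lying in distinct $\tau$-orbits. The cokernel of such a map is pure, and the curves in a filtration of it are ordinary. This proves the claim.

By Theorem~\ref{count}(1) and linearity, $[G\omega]=[G]-(\sum\mu_i\,G\cdot E_i)u$ for all torsion $G$. The pairing is then symmetric, by Serre duality. Also $K\cdot G=\chi(\OO,G)-\chi(\OO,G\omega^{-1})=-\sum\mu_iE_i\cdot G$, which identifies $K$. Finally $\chi(G,\OO)-\chi(\OO,G)=K\cdot G$. So the Euler form is symmetric exactly when $K=0$ in $N^1$, and this happens exactly when there are no $E_i$.
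\end{proof}

\section{The ruled case}\label{dichotomy}

From now on $K$ is not numerically trivial, so $K\cdot H<0$. Let $L,L'$ be ideals and $\xi=[L']-[L]\in N^1$. By bilinearity and Serre duality,
\begin{gather}
2\chi(L,L')=\chi(L,L)+\chi(L',L')+\xi^2-K\cdot\xi,\label{rr}\\
\Ext^2(L,L')=0\quad\text{if }H\cdot(\xi-K)>0.\label{van}
\end{gather}
In particular every ideal lies in $\fM$, and $\chi(L,L)\leq1$. If $L'$ is the kernel of a surjection from $L$ to a torsion object $G$, then
\begin{equation}\label{mod}
\chi(L',L')=\chi(L,L)-2\chi(L,G)-K\cdot G-G^2 .
\end{equation}

\begin{lemma}[Hodge index theorem]\label{hodge}
The form on $N^1$ is negative definite on $H^\perp$.
\end{lemma}
\begin{proof}
As the form is nondegenerate and $H^2>0$, it suffices to rule out an integral class $\xi$ with $H\cdot\xi=0$ and $\xi^2>0$. Write $\xi=aH-\sum G_i$, with each $G_i$ a curve.

Given an ideal $L$ and a curve $G$, choose $j$ with $0<\chi(L,G(j))\leq\deg G$. Since $\Ext^2(L,G(j))=0$, there is a nonzero map $L\to G(j)$. By \eqref{mod}, passing to its kernel lowers $\chi(L,L)$ by at most a constant depending only on $G$.

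Starting from $\OO(na)$ we thus obtain ideals $L_n$ with $[L_n]-[\OO]=n\xi$ and $\chi(L_n,L_n)\geq-cn$ for some constant $c$. By \eqref{rr} and \eqref{van}, $\dim\Hom(\OO,L_n)\to\infty$. But a nonzero map $\OO\to L_n$ has zero-dimensional cokernel, so it is an isomorphism because $\OO$ is locally free. This is a contradiction.
\end{proof}

The next lemma is where the existence of the degree shift is used most strongly.

\begin{lemma}\label{small}
Let $G$ be a curve with $G^2\leq0$ and $K\cdot G<0$, and put $e=\sum G\cdot E_i$.
\begin{enumerate}[(1)]
\item Either $G^2=-1$ and $e=1$, or $G^2=0$ and $e=2$.
\item If $G^2=0$, then non-isomorphic curves of class $[G]$ have no point in common.
\item If all the points of $G$ lie on one curve $E$, then $d\,(H\cdot G)=e\,(H\cdot E)$. In particular $d=E^2>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). Since $K\cdot E_i=-\mu_iE_i^2$, the curve $G$ is not of the form $\Phi_iy$. So the $G|_{E_i}$ are torsion sheaves, of total length $e\geq1$. Comparing Hilbert polynomials gives $\Hom(G,G\omega)=0$. Hence $\dim\Ext^1(G,G)=G^2+1$.

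Let $G'$ be the kernel of $G\to\bigoplus\Phi_i(G|_{E_i})$, so that $[G']=[G\omega]$. In the exact sequence
\[\Ext^1(G,G)\to\textstyle\bigoplus\Ext^1(G|_{E_i},G|_{E_i})\to\Ext^2(G,G')\cong\Hom(G',G\omega)^*\]
the middle term has dimension at least $e$, and the last has dimension at most $1$. So $e\leq G^2+2$. If $e=1$, then $G$ is ordinary, and $G^2$ is odd by Theorem~\ref{count}(2).

(2). Suppose $G\not\cong G_1$ have the same class and a common point $p$. Then $\RHom(G,G_1)=0$. Put $G_2=\ker(G_1\to p)$. We get $\Ext^2(G,G_2)\cong\Ext^1(G,p)\neq0$, so $G_2$ embeds in $G\omega$. This contradicts the Hilbert polynomials, as $-K\cdot G>\mu(p)$.

(3). Take $G$ very general in its component $M$. We claim that $G$ is ordinary and that $\det(F|_E)$ is constant for $F\in M$. This is clear if $G^2=-1$, when $M$ is a point.

Suppose $G^2=0$. By (2), the divisors of the very general members of $M$ have disjoint supports. So they have the form $b+\iota b$, for an automorphism $\iota$ of $E$ with $\iota^2=1$. The kernels of the maps to $p_b$ are curves with divisors $\tau b+\iota b$, and (2) applies to them too. Hence $\iota\tau^{-1}$ also has square $1$. So $\iota$ conjugates $\tau$ to $\tau^{-1}$, and has the form $b\mapsto c-b$. The claim follows.

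For an ordinary curve $F$ with $e$ points, all on $E$, put
\[\rho(F)=\mu\det(F|_E)+\chi(\OO,F)\,t\in\Pic E.\]
By Lemma~\ref{hecke}, $\rho$ takes the same value on similar curves. It takes the same value on $F$ and $F\omega$ by Theorem~\ref{count}(1), and it is constant on $M$. So Theorem~\ref{count}(3) gives $\rho(G(n))=\rho(G)$ for some $n\neq0$. That is, $n(\mu e\,s+(H\cdot G)\,t)=0$. Now eliminate $s$ using \eqref{commute}, and recall that $t$ is not torsion.
\end{proof}

\begin{prop}\label{threshold}
Either $H$ is a positive multiple of $-K$, or there is a curve $F$ with $F^2=0$ that has exactly two points, lying on distinct curves $E_1$ and $E_2$. In the second case, if $G$ is a curve with $F\cdot G\leq0$ and $K\cdot G<0$, then $G=F$ in $N^1$.
\end{prop}
\begin{proof}
Put $P_\lambda=H+\lambda K$. By Lemma~\ref{hodge} and $K\cdot H<0$, the equation $P_\lambda^2=0$ has a smallest positive root $\lambda_0$. Put $P=P_{\lambda_0}$. If $P=0$ we are in the first case, so assume $P\neq0$. Then $P\cdot H>0$, and $P^2=0$ gives $P\cdot K<0$.

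Call a curve $G$ \textit{special} if it is as in Lemma~\ref{small}(3). For such $G$ there is $\lambda_1>0$ with $P_{\lambda_1}\cdot G=P_{\lambda_1}\cdot E=0$, and $E^2>0$. By Lemma~\ref{hodge}, either $P_{\lambda_1}^2<0$ or $P_{\lambda_1}=0$. In both cases $\lambda_1>\lambda_0$. So $P\cdot G>0$ for every special curve.

We claim $P\cdot G\geq0$ for every curve $G$. Otherwise $K\cdot G<0$ and $P_\lambda\cdot G=0$ for some $0<\lambda<\lambda_0$. Then $G^2<0$ by Lemma~\ref{hodge}. So $G$ is special by Lemma~\ref{small}(1), a contradiction.

There are integers $a\gg0$ and $b$ with $\epsilon=b-a\lambda_0\in[0,\frac14)$. Put $\xi=aH+bK=aP+\epsilon K$. By \eqref{rr},
\[2\chi(\OO,\OO(a)\omega^b)=a(2\epsilon-1)P\cdot K+O(1)>0 .\]
So by \eqref{van} there is a nonzero map $\OO\to\OO(a)\omega^b$, and $\xi$ is a sum of classes of curves. Hence $0\leq P\cdot\xi=\epsilon P\cdot K$. This forces $\epsilon=0$, and all these curves are orthogonal to $P$. One of them, say $F$, has $K\cdot F<0$.

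Let $G$ be any curve with $P\cdot G=0$ and $K\cdot G<0$. Then $G^2\leq0$ and $G$ is not special. By Lemma~\ref{small}, $G^2=0$ and $G$ has one point on each of two distinct curves. By Lemma~\ref{hodge}, $G$ is proportional to $P$. This applies to $F$, and since all such $G$ have $\sum G\cdot E_i=2$, they are all equal to $F$ in $N^1$.
\end{proof}

\begin{prop}\label{ruled}
In the second case of Proposition~\ref{threshold}, $D\cong\C(E_1)(x;\tau)$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{proper} to the component of $F$. Any fibre of the resulting family is filtered by curves orthogonal to $F$, one of which has $K\cdot G<0$. So by Proposition~\ref{threshold} the fibre is a curve. We obtain a smooth projective curve $C\subset\fM$ with universal family $\FF$, all of whose members $F_c$ are ordinary. By Lemma~\ref{small}(2), taking the point on $E_i$ identifies $C$ with $E_i$, for $i=1,2$. We use the identification $C=E_1$, and put $\mathsf k=\C(C)$.

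The modifications $\FF^{(m,n)}$ of Lemma~\ref{hecke} are families over $C$. Write $\Phi_{(n)}$ for the transform with kernel $\FF^{(n,0)}$, and let $y$ be a line bundle. A simple object $T$ is a quotient of at most one fibre, so $\RHom(\Phi_{(n)}y,T)$ vanishes in negative degrees by (F3). Hence $\Phi_{(n)}y\in X$. For $p\in E_1$, the complex $\RR(\FF,p)$ is a sheaf of length one in degree $1$, so $\mu_1\rk\Phi_{(0)}y=1$. Thus $L=\Phi_{(0)}\OO_C$ has rank one.

Transforms of torsion sheaves, and transforms along families of zero-dimensional objects, are torsion. So modulo torsion every $\Phi_{(n)}y$ is identified with $L$, once $y$ is generically trivialised. In particular $\mathsf k$ embeds in the endomorphism ring of $L$ modulo torsion, which is $D$.

By Theorem~\ref{count}(2), $\mu_1=\mu_2$. So $F_c^{(1,0)}$ and $F_{\tau c}^{(0,1)}$ have the same class and the same point on $E_1$. By Lemma~\ref{small}(2) they are isomorphic. Hence $\FF^{(1,0)}\cong\tau^*\FF^{(0,1)}\otimes\MM$ for a line bundle $\MM$ on $C$. Modulo torsion this gives $x\in D^\times$ which normalises $\mathsf k$ and acts on it as $\tau^{\pm1}$. Let $D'=\mathsf k(x;\tau^{\pm1})\subseteq D$. We must show that $D'=D$.

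Let $W_n\subseteq D$ be the union over $y$ of the images of the spaces $\Hom(\Phi_{(n)}y,L)$. It is a $\mathsf k$-vector space. Iterating the isomorphism above embeds $\FF^{(n,0)}$ in a twist of $\tau^{i*}\FF$ for each $0\leq i\leq n$. So $W_n$ contains $1,x,\dots,x^n$.

On the other hand, by Step~2 of the proof of Theorem~\ref{count}, $\RR(\FF^{(n,0)},\FF)$ is a sum of line bundles on the graphs of $\tau^0,\dots,\tau^n$, placed in degree $1$. By (F3), $\dim\Hom(\Phi_{(n)}y,L)=(n+1)|\deg y|+O(1)$ as $\deg y\to-\infty$. So $\dim_{\mathsf k}W_n\leq n+1$, and $W_n\subseteq D'$.

Every element of $D$ has the form $\alpha\beta^{-1}$ with $\alpha,\beta\colon\OO(-m)\to L$. For $n\gg0$ we have $\chi(F^{(n,0)},\OO(-m))<0$. So by (F3) there is a nonzero map $w\colon\Phi_{(n)}y\to\OO(-m)$ when $\deg y\ll0$. It is nonzero modulo torsion. Then $\alpha\beta^{-1}=(\alpha w)(\beta w)^{-1}\in D'$.
\end{proof}

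\section{The del Pezzo case}\label{delpezzo}

In this section $H$ is a positive multiple of $-K$. Then every $E_i$ has positive square. So by Lemma~\ref{hodge} there is a single curve of points $E$, with $d=E^2>0$ and $K=-\mu E$. Every curve has positive intersection with $E$, and so has a point. For sheaves on $E$ we write $\chi_E$ for the Euler form.

\begin{lemma}\label{nak}
Let $x\in D^b(X)$. If $x|_E=0$, then $x=0$. If $x|_E$ is a vector bundle of rank $\mu$, then $x$ is an ideal.
\end{lemma}
\begin{proof}
Every nonzero $M\in X$ has a point as a quotient, so $H^0(M|_E)\neq0$. Since $M|_E$ always lies in degrees $-1,0$, the sheaf $H^0(H^i(x)|_E)$ embeds in $H^i(x|_E)$. This proves the first claim, and shows in the second case that $x$ is an object of rank one. If $T$ is its torsion subobject, then $(x/T)|_E$ is a sheaf. So $T|_E$ is a subsheaf of $x|_E$ of rank zero, and $T=0$.
\end{proof}

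\subsection*{A rigid ideal}

Call an ideal $L$ \textit{rigid} if $\chi(L,L)=1$. By \eqref{rr} and \eqref{van}, two rigid ideals with the same class in $N^1$ admit nonzero maps in both directions, so they are isomorphic.

Suppose that $L$ is locally free, and that $y$ is a quotient bundle of $V=L|_E$ of rank $s$. By \eqref{mod}, the kernel $L_y$ of $L\to\Phi y$ satisfies
\begin{equation}\label{gain}
\chi(L_y,L_y)=\chi(L,L)+s(\mu-s)d-2\chi_E(V,y).
\end{equation}
There is also an exact sequence $0\to\Psi y\to L_y|_E\to\ker(V\to y)\to0$.

If $\chi(L,L)$ is maximal among ideals, then $L$ is locally free by \eqref{mod}, and $V$ is stable by \eqref{gain}. If $L$ is rigid, then so is $L(-E)$, and therefore $L(-E)\cong L\omega$.

\begin{lemma}\label{affine}
If $\chi(L,L)$ is maximal, then $\Ext^1(L(-nE),L)=0$ for $n\gg0$.
\end{lemma}
\begin{proof}
Choose $m\gg0$ and put $M_j=\OO(-m)(-jE)$. Then $\Ext^1(M_0,L)=0$. For $j\geq0$,
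\[\Ext^2(\Phi(M_j|_E),L)\cong\Ext^1(\Psi^{j+1}(M_0|_E),V)=0 .\]
So $\Ext^1(M_j,L)=0$ for all $j$, by induction.

By \eqref{rr} there is an embedding $L(-n_0E)\to M_0$. Its cokernel $G$ is pure. Applying $(-jE)$, we see that $\Ext^1(L(-(n_0+j)E),L)$ embeds in $\Hom(L,G(-jE)\omega)^*$. To show that this vanishes for $j\gg0$, we may assume that $G$ is a curve. If $G=\Phi y$, it vanishes because $\deg\Psi^jy\to-\infty$. Otherwise the $G(-jE)$ form a strictly decreasing chain of subobjects of $G$. So the finite dimensional spaces $\Hom(L,G(-jE)\omega)$ decrease and have zero intersection.
\end{proof}

\begin{prop}\label{rigid}
There is a rigid ideal.
\end{prop}
\begin{proof}
Suppose not, and choose $L$ with $\chi(L,L)$ maximal. Then $\fM$ has positive dimension at $L$. By Lemma~\ref{ideals} there is a nonconstant family $\LL$ of ideals of class $[L]$ over a smooth projective curve $\Gamma$. The fibres of $\VV=\LL|_E$ are stable. By Atiyah's classification \cite{At}, after passing to a cover of $\Gamma$ and twisting by a line bundle on $\Gamma$, we have $\VV\cong V\otimes\mathcal Y$. Here $\mathcal Y$ is the pullback of the Poincar\'e bundle along a map $\pi\colon\Gamma\to\Pic^0E$.

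Suppose $\pi$ is constant. Then $\Phi_\LL(y)|_E$ vanishes whenever $R\Gamma(\Gamma,y)=0$, and so does $\Phi_\LL(y)$ by Lemma~\ref{nak}. Choose a line bundle $y$ with $h^0(y)=1$ and $h^1(y)=0$. For almost all $c\in\Gamma$ the bundle $y(-c)$ has no cohomology, so $\LL_c\cong\Phi_\LL(y)$. Thus $\LL$ is constant, a contradiction.

So $\pi$ is nonconstant. Then $\tau_*\mathcal Y\cong\mathcal Y\otimes\MM$, where $\MM$ is a line bundle of degree zero on $\Gamma$. It is not torsion, because $t$ is not. Write $\mathcal Ext$ and $\mathcal Hom$ for the relative sheaves on $\Gamma$. By Serre duality in families, for $j\geq0$
\[\mathcal Ext^1(\Phi\Psi^j\VV,\LL)\cong\mathcal Hom(\Psi^{j+1}\VV,\VV)\cong\Hom(\Psi^{j+1}V,V)\otimes\MM^{-j-1},\]
and the other $\mathcal Ext$ sheaves vanish. Therefore $\mathcal Ext^1(\LL/\LL(-nE),\LL)$ is filtered by nontrivial line bundles of degree zero, and has no nonzero map to $\OO_\Gamma$. Now consider the composite
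\[\mathcal Ext^1(\LL/\LL(-nE),\LL)\to\mathcal Ext^1(\LL,\LL)\to\mathcal Ext^1(\VV,\VV)\cong\OO_\Gamma .\]
Take $c\in\Gamma$ with $d\pi\neq0$ at $c$. The second map is nonzero at $c$, since it sends the Kodaira--Spencer class to $d\pi$. The first is surjective at $c$ for $n\gg0$, by Lemma~\ref{affine}. This is a contradiction.
\end{proof}

\begin{prop}\label{thin}
The points of $X$ have multiplicity $\mu=1$.
\end{prop}
\begin{proof}
We first note that, given ideals $L''\subseteq L$ and $L'$, only finitely many objects between $L''$ and $L$ are isomorphic to $L'$. Indeed, consider the pairs $([\alpha],[\beta])$ in $\bbP\Hom(L',L)\times\bbP\Hom(L'',L')$ for which $\alpha\beta$ is a multiple of the inclusion. They form a closed subset. As $\alpha\beta$ is never zero, the ample bundle $\OO(1,1)$ is trivial on this subset, so it is finite.

Let $L$ be rigid and suppose $\mu\geq2$. As $V=L|_E$ is stable, its degree $\delta$ is coprime to $\mu$. Choose $0<s<\mu$ and $\delta'$ with $\mu\delta'-s\delta=1$. Each stable bundle $y$ of rank $s$ and degree $\delta'$ receives a nonzero map from $V$. This map is surjective, because no fraction strictly between $\delta/\mu$ and $\delta'/s$ has denominator at most $s$.

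We obtain infinitely many ideals $L(-E)\subset L_y\subset L$, all of the same class. By \eqref{gain}, $\chi(L_y,L_y)=s(\mu-s)d-1$. If this is positive, the $L_y$ are rigid and hence isomorphic, contrary to the first paragraph.

So $\mu=2$ and $d=1$. The line bundles $\Psi y$ and $y'=\ker(V\to y)$ then have the same degree, and are non-isomorphic for all but finitely many $y$. For these $y$ we have $L_y|_E\cong\Psi y\oplus y'$. By \eqref{gain}, the kernel $L_y'$ of $L_y\to\Phi\Psi y$ is rigid. It contains $L(-2E)$. It determines $y$, since the image of $L'_y|_E$ in $V$ is $y'$. This again contradicts the first paragraph.
\end{proof}

\subsection*{A commutative surface}

Fix a rigid ideal $L_0$. Let $V_0$ be the line bundle $L_0|_E$, and put $I_b=\ker(L_0\to p_b)$. Then $\chi(I_b,I_b)=-1$. By Lemma~\ref{ideals} the ideals form an open subset of $\fM$. Let $Y$ be its connected component containing the $I_b$. It is separated of dimension two, and proper by Lemma~\ref{ideals}. So it is a smooth projective surface.

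The complex $\RR(\LL,p)$ attached to the twisted universal family has rank one. Its determinant therefore removes the twist. We obtain a universal family $\LL$ such that $\det\RR(\LL,p)$ is numerically trivial for all points $p$. By Serre duality the same holds for $\det\RR(p,\LL)$.

Let $L\in Y$. By \eqref{van} and Hilbert polynomials, $\RHom(L_0,L)=0$, and $\RHom(L,L_0)=0$ unless $L$ is some $I_b$. If $\Ext^1(p_b,L)\neq0$, then the nonsplit extension is a rigid ideal, so it is $L_0$ and $L\cong I_b$. In particular $\iota\colon b\mapsto I_b$ is injective.

\begin{prop}\label{Y}
$Y$ is a rational surface, and $\iota$ embeds $E$ as an anticanonical curve with $E^2=d$. The complex $\RR(\LL,L_0)$ is a line bundle on $E$ placed in degree $1$, and
\[\RR(\LL,\LL)\cong\II_\Delta\otimes(\OO_Y(E)\boxtimes\OO_Y)[-1].\]
\end{prop}
\begin{proof}
Away from the diagonal, $\RR(\LL,\LL)$ is a line bundle in degree $1$. Near the diagonal it is a map $\OO\to\OO^2$ whose entries generate $\II_\Delta$, because the Kodaira--Spencer map is bijective. So $\RR(\LL,\LL)\cong\II_\Delta\otimes\MM[-1]$, where $\MM=\det\RR(\LL,\LL)^{-1}$. Restricting to the diagonal gives $\MM|_\Delta\cong-K_Y$.

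Let $\partial$ be the zero divisor of the determinant of $\RR(\LL,L_0)$. It is a positive multiple $m\,\iota(E)$. From $[I_b]=[L_0]-[p_b]$ we get, numerically,
\begin{equation}\label{slices}
\MM|_{Y\times\{I_b\}}\equiv\partial,\qquad\MM|_{\{I_b\}\times Y}\equiv0 .
\end{equation}
Line bundles on $\bbP^1\times\bbP^1$ are exterior products. So $(K_Y+\partial)\cdot C=0$ for every rational curve $C\subset Y$.

Next we pull back to $E\times E$. Normalise $\PP$ so that $\RR(L_0,\PP)$ is trivial. Up to a twist, $\iota^*\LL$ is the kernel $\II$ of $L_0\otimes\OO_E\to\PP$, and
\[[\RR(\II,\II)]=[\RR(\PP,\PP)]-[\RR(\PP,L_0)].\]
The first term has as its first Chern class the graph of $\tau$ minus the diagonal, which is numerically zero. By Serre duality, the second is a line bundle of degree $d$ pulled back from the first factor. So $\MM$ pulls back numerically to an exterior product. Using \eqref{slices},
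\[-K_Y\cdot\iota(E)=\partial\cdot\iota(E)=d .\]
By adjunction $\iota(E)^2=2p_a-2+d\geq d$, while $m\,\iota(E)^2=d$. Hence $m=1$ and $p_a=1$, so that $\iota$ is an embedding and $\partial=E$.

Now $E$ is nef with $K_Y\cdot E<0$, so $Y$ is birationally ruled. Its N\'eron--Severi space is therefore spanned by rational curves together with $E$, which has positive square. All of these are orthogonal to $K_Y+E$. So $K_Y\equiv-E$ and $K_Y^2>0$, and $Y$ is rational. The formula for $\MM$ follows from \eqref{slices}.
\end{proof}

Let $C\subset Y$ be a smooth rational curve with $C^2\geq0$, general in its linear system, and put $L_C=\Phi_\LL(\OO_C)$.

\begin{lemma}\label{LC}
\begin{enumerate}[(1)]
\item $\RHom(L_0,L_C)=0$ and $\RHom(L_C,L_0)=\C^{C\cdot E}$.
\item If $C'$ is another such curve, transverse to $C$, and $n=C^2+1-C\cdot C'\geq0$, then $\RHom(L_C,L_{C'})=\C^n$.
\item $L_C$ is a rigid ideal, and $L_C|_E\cong V_0\otimes t\otimes\tau_*\OO_E(-C)$.
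\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from (F3) and Proposition~\ref{Y}. The same results identify $\RHom(L_C,L_{C'})$ with the evaluation complex $H^0(C,K_C(E))\to\C^{C\cap C'}$. As $K_C(E)$ has degree $C^2$, this gives (2).

The complex $\LL|_E$ on $C\times E$ has length two and rank one. It is a line bundle except at the points $(b,\tau b)$ with $b\in C\cap E$. So it is $\II_W\otimes(\OO_C\boxtimes(V_0\otimes t))$, where $W$ is a subscheme with exactly this support; here we use $\det(I_b|_E)=V_0\otimes t$. The direct image on $E$ is $L_C|_E$. By (1) and Corollary~\ref{canonical},
\[\operatorname{length}W=\deg V_0-\deg L_C|_E=\chi(L_C,L_0)-\chi(L_0,L_C)=C\cdot E .\]
So $W$ is reduced and projects injectively to $E$. This gives the formula for $L_C|_E$, and $L_C$ is an ideal by Lemma~\ref{nak}. Taking $C'\in|C|$ in (2) gives $\chi(L_C,L_C)=1$.
\end{proof}

We recall the regular $\Z$-algebras attached to line bundles on $E$ \cite{ATV,BP}, \cite[Propositions~4.2.1 and 5.1.2]{VdB11}. The data are either $\MM_0\not\cong\MM_1$ of degree $3$, or pairwise non-isomorphic $\MM_0,\MM_1,\MM_2$ of degree $2$. Put $\ell=2$ or $\ell=3$ accordingly. The data define a quadratic or cubic regular $\Z$-algebra $\mathcal A$ of quadratic growth, with
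\[\mathcal A_{ij}=H^0(\MM_i\otimes\dots\otimes\MM_{j-1})\quad\text{for }0\leq i<j\leq\ell .\]
The images $P_n$ in $\qgr\mathcal A$ of the indecomposable projectives satisfy $\Hom(P_j,P_i)=\mathcal A_{ij}$. The objects $P_\ell,\dots,P_0$ form a strong exceptional collection. The resolutions of the simple modules show that they generate every $P_n$.

In the quadratic case $\mathcal A$ comes from the Sklyanin algebra whose automorphism is a translation carrying $\MM_0$ to $\MM_1$. In the cubic case, suppose $\MM_0\otimes\MM_2^{-1}$ is not torsion. Then by \cite[Theorem~5.1]{Pr} and its proof, $\mathcal A$ has the same function field as a Sklyanin algebra whose automorphism has infinite order.

\begin{theorem}\label{sklyanin}
$D$ is the function field of a Sklyanin algebra whose automorphism has infinite order.
\end{theorem}
\begin{proof}
By Proposition~\ref{Y}, $Y$ is a weak del Pezzo surface. So either it has a birational morphism to $\bbP^2$, or it is one of the Hirzebruch surfaces $\mathbb F_0$, $\mathbb F_2$. In the first case let $C_1,C_2$ be the pullbacks of a general line and a general conic, and put $\ell=2$. In the second let $C_1$ be a fibre, $C_2$ a general section with $C_2^2=2$, and $C_3\in|C_1+C_2|$ general, and put $\ell=3$.

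Put $L_i=L_{C_i}$ and $V_i=L_i|_E$. By Lemma~\ref{LC}, $L_\ell,\dots,L_0$ is a strong exceptional collection. For $j>i$ we have
\[\RHom(L_j,L_i(-E))=\RHom(L_j,L_i\omega)=\RHom(L_i,L_j)^*[-2]=0 .\]
So $\Hom(L_j,L_i)=\Hom(V_j,V_i)$, compatibly with composition.

Put $\MM_i=V_i\otimes V_{i+1}^{-1}$. By Lemma~\ref{LC}(3) these bundles have degree $5-\ell$, and $\MM_{\ell-1}\cong\MM_0\otimes t$. Suppose $\ell=3$ and $\MM_i\cong\MM_{i+1}$. Then the Koszul sequence on $E$ lifts to a complex $L_{i+2}\to L_{i+1}^2\to L_i$, which is exact by Lemma~\ref{nak}. This gives $\chi(L_i,L_{i+2})=-1$, which is false. So the $\MM_i$ define a regular $\Z$-algebra $\mathcal A$. As $t$ is not torsion, its function field $D'$ is that of a Sklyanin algebra whose automorphism has infinite order.

The collections $(L_i)$ and $(P_i)$ have the same endomorphism algebra. So there is a fully faithful exact functor $\Theta$, from the category generated by the $P_i$ to $D^b(X)$, with $\Theta P_i=L_i$. Put $L_n=\Theta P_n$ for all $n\geq0$.

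For $b\in E$, consider the module $\bigoplus_{i\leq\ell}\Hom(L_i,p_b)$ over the endomorphism algebra. It is given by the fibres of the $V_i$ at $b$, so it agrees with the module coming from the point module of $\mathcal A$ at $b$. Hence $\RHom(L_n,p_b)=\C$ for all $n$ and $b$. By Lemma~\ref{nak} each $L_n$ is an ideal. Since $\Hom(L_j,L_i)=\mathcal A_{ij}$, we get an embedding $D'\subseteq D$ whose image consists of the ratios of maps $L_n\to L_0$.

It remains to prove equality. Every element of $D$ has the form $\alpha\beta^{-1}$ with $\alpha,\beta\colon\OO(-m)\to L_0$. By \eqref{rr} and \eqref{van}, $L_0(-cE)$ embeds in $\OO(-m)$ for $c\gg0$. The resolutions of the simple $\mathcal A$-modules show that $\deg L_n|_E$ is linear in $n$. So the codimension of $\Hom(L_n,L_0(-cE))$ in $\Hom(L_n,L_0)$ is at most
\[\textstyle\sum_{j<c}\dim\Hom(L_n|_E,\Psi^jV_0)=O(n).\]
But $\dim\Hom(L_n,L_0)$ grows quadratically. Hence there is a nonzero map $w\colon L_n\to\OO(-m)$ for $n\gg0$, and $\alpha\beta^{-1}=(\alpha w)(\beta w)^{-1}\in D'$.
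\end{proof}

Together with Propositions~\ref{threshold}, \ref{ruled} and \ref{thin}, this proves Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose some point is periodic under $\omega$. It is then represented by a graded module $M$ of bounded Hilbert function, with an injective endomorphism $\phi$ of positive degree. The module $M/(1-\phi)M$ is finite dimensional. The ideal $A_{>0}$ does not act nilpotently on it, since $(1-\phi)M$ contains no nonzero homogeneous element. This contradicts the hypothesis, so $X$ is generic.

Also $NK=rH$, so $K$ is not numerically trivial. By Corollary~\ref{canonical}, $r<0$. So $H$ is a positive multiple of $-K$, and Theorem~\ref{sklyanin} applies.
\end{proof}

\end{document}
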